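\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P^1(K)}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\sh}{\mathsf h}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ord}{ord}
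\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Growth of invariants for unitary groups of rank 2]{Uniform growth of invariants for mod $p$ representations of $p$-adic unitary groups of rank 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a Hecke eigenspace of mod $p$ automorphic forms on a definite unitary group in two variables, with infinite level at a $p$-adic place where the group is quasi-split, and let $K$ be the completion at that place. Kozio\l\ and Morra showed, under tameness and genericity hypotheses, that $\pi$ has Gelfand--Kirillov dimension $[K:\Q_p]$. This measures the invariants of the principal congruence subgroups. We prove that $\dim\pi^U$ is comparable to the number of orbits of $U$ on $\PP$, uniformly over all pro-$p$ $\cO_K$-congruence subgroups $U$ of $\SL_2(K)$. There is no hypothesis on $p$, on $K$, or on the residual Galois representation. At level $\Gamma_0(\varpi^n)$ the dimension is $O(n)$, and there are no newforms of large conductor. We also show that the estimate can fail for general compact open subgroups.
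\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and main result}

Let $p$ be a prime number and $K$ an extension of $\Q_p$ of degree $d$, with uniformizer $\varpi$ and residue field of size $q$. A basic question about the mod $p$ representations of $\GL_2(K)$ and $\mathrm U_{1,1}(K)$ cut out of spaces of automorphic forms is the size of their spaces of invariants. In global terms, one asks for the multiplicity of a mod $p$ system of Hecke eigenvalues as a function of the level at $p$. For $\GL_2(\Q_p)$ the irreducible representations are explicit. Morra \cite{Mor} computed their invariants under the classical congruence subgroups, and Hu \cite{Hu} obtained linear bounds for the subgroups of matrices which are diagonal modulo $p^n$.

For $K\neq\Q_p$ there is no such explicit model, and progress has centred on the Gelfand--Kirillov dimension. For an admissible representation $\pi$ with a central character, this dimension equals $d$ exactly when
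\begin{equation}\label{GK}
\dim\pi^{\Gamma(\varpi^n)}\asymp q^n,
\end{equation}
where $\Gamma(\varpi^n)$ is the principal congruence subgroup (see \cite[Prop.~2.18]{EP}). Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS} proved \eqref{GK} for $\GL_2$ in a generic unramified situation. The main theorem of Kozio\l\ and Morra \cite[Thm.~1.1]{KM} is \eqref{GK} for the unramified group $\mathrm U_{1,1}(K)$. It assumes that $K/\Q_p$ is unramified and that the residual parameter satisfies Taylor--Wiles conditions, is unramified outside $p$, and is tame and $12$-generic at $p$. More recently, Sorgdrager \cite{Sor1,Sor2} and Zhao \cite{Zhao} obtained \eqref{GK} for quaternionic eigenspaces with $p>2$, $K$ arbitrary and absolutely irreducible residual representation; see the account in \cite{DLLM}. Zhao also shows that these eigenspaces are admissible over a ramified elliptic torus.

We determine the order of magnitude of $\dim\pi^U$ for all congruence subgroups at once. Let $F/F^+$ be any CM extension, $\mathbb G$ the unitary group of a totally definite hermitian plane, and $v\mid p$ a place of $F^+$ at which $\mathbb G$ is quasi-split. Put $K:=F_v^+$ and identify $\mathbb G^{\mathrm{der}}(K)$ with $\SL_2(K)$. Let $\mathsf K^v\subset\mathbb G(\mathbb A_{F^+}^{\infty,v})$ be a compact open subgroup. Let $\mathbb T$ be a commutative algebra generated by the unramified Hecke operators at almost all split places and by finitely many further Hecke operators away from $v$. Let $\fm$ be a maximal ideal of $\mathbb T$, with residue field a large finite field $\F$ of characteristic $p$, such that
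$$\pi:=C^\infty\big(\mathbb G(F^+)\backslash\mathbb G(\mathbb A_{F^+}^\infty)/\mathsf K^v,\ \F\big)[\fm]\neq0.$$
The representation $\pi(\overline r)$ of \cite[Thm.~1.1]{KM} is of this form.

By an \emph{$\cO_K$-congruence subgroup} we mean a group $\SL_2(K)\cap(1+\fJ)$, where $\fJ\subset M_2(K)$ is an $\cO_K$-lattice with $\fJ^2\subset\fJ$. Examples are $\Gamma(\varpi^n)$, $\Gamma_1(\varpi^n)$, $\Gamma_0(\varpi^n)$ and its pro-$p$ radical $\Gamma_0^+(\varpi^n)$, and the norm one units of any $\cO_K$-order.

\begin{thm}\label{main}
There is a constant $C$, depending only on $\pi$, such that every pro-$p$ $\cO_K$-congruence subgroup $U$ satisfies
$$C^{-1}\,|U\backslash\PP|\ \le\ \dim_\F\pi^U\ \le\ C\,|U\backslash\PP|.$$
The upper bound also holds when $U$ is not pro-$p$. In particular,
$$\dim\pi^{\Gamma(\varpi^n)}\asymp q^n,\qquad\dim\pi^{\Gamma_1(\varpi^n)}\asymp q^{n/2},\qquad\dim\pi^{\Gamma_0^+(\varpi^n)}\asymp n.$$
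\end{thm}

The first special case is the conclusion of \cite[Thm.~1.1]{KM}, with none of the hypotheses listed above. In the third case, the bound that follows from \eqref{GK} is $O(q^{n/2})$, which is exponential in $n$.

At level $\Gamma_0$ we prove more, namely a mod $p$ counterpart of the theory of oldforms \cite{Cas1}. Let $\chi$ be a smooth $\F$-valued character of the diagonal torus of $\SL_2(\cO_K)$. For $i,j\in\Z$, let $\pi^\chi_{i,j}$ be the space of $\chi$-eigenvectors fixed by $\left(\begin{smallmatrix}1&\varpi^i\cO_K\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\varpi^j\cO_K&1\end{smallmatrix}\right)$. Thus $\pi^\chi_{0,n}$ is the space of eigenforms of level $\Gamma_0(\varpi^n)$ and character $\chi$.

\begin{thm}\label{newforms}
If $i+j$ is large enough, then $\pi^\chi_{i,j}=\pi^\chi_{i-1,j}+\pi^\chi_{i,j-1}$. Moreover $\dim\pi^\chi_{0,n+2}-\dim\pi^\chi_{0,n}$ is constant for large $n$.
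\end{thm}

One might hope that Theorem \ref{main} holds for every compact open subgroup. This is false, for instance in the setting of \cite{KM} whenever $d$ is even.

\begin{thm}\label{sharp}
Suppose that $K$ is a quadratic extension of a $p$-adic field $K'$, and let $D\subset M_2(K)$ be the quaternion division algebra over $K'$. Let $S$ be a sufficiently small open subgroup of $\SL_1(D)$. Then $S$ has finitely many orbits on $\PP$, but $\pi^S$ is infinite-dimensional. Hence the upper bound of Theorem \ref{main} fails for the family $S\cdot\Gamma(\varpi^n)$.
\end{thm}

We do not decide whether the bound extends to all compact open subgroups when $K$ has no such subfield. We also do not compute the constants in Theorems \ref{main} and \ref{newforms}.

\subsection{Strategy}

We start from two known ideas. The Casimir operators on $p$-adic automorphic forms are given by the Sen polynomial of the Galois representation (Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS}). An infinitesimal character constrains the reduction modulo $p$ (Sorgdrager \cite{Sor1,Sor2}). Sorgdrager expresses the constraint through leading terms in a graded Iwasawa algebra. We need it in a form which keeps all the terms.

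To this end we attach to $\pi$ a set of linear forms on $\mathfrak{sl}_2(K)$ with values in the period space $B^{\varphi=p}$, and show that these forms are nilpotent. For a form which vanishes on the diagonal torus, nilpotence says that the product of its two remaining coordinates is zero. Since $B$ is a domain, one of them is zero.

In terms of $\pi$, this means that $(u-1)(w-1)$ kills a vector fixed by the torus whenever $u$ and $w$ are opposite unipotent elements lying a few steps outside its stabilizer. We amplify this statement, using the identity $(u-1)^p=u^p-1$, until it no longer refers to the level of the vector (Proposition \ref{unipotent}). It follows that each increase of the conductor adds a bounded number of eigenforms. Elliptic tori are easier. Diagonalizing the trace form on the Lie lattice of $U$ reduces Theorem \ref{main} to these two cases.

\subsection{Structure of the paper}

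Section \ref{sec:not} fixes notation. Section \ref{sec:supp} defines the support of a module and gives a criterion for it to be nilpotent. Sections \ref{sec:prop} and \ref{sec:bounds} derive the estimates for any admissible representation with nilpotent support. Section \ref{sec:global} proves the three theorems above. The estimate on Sen operators used there is proved in Appendix \ref{app}.

\section{Notation}\label{sec:not}

\subsection{Constants and coefficients}
The letters $c,C,\epsilon$ denote positive constants, with $c$ an integer. They may change from line to line and may depend on the data that have been fixed, but not on running indices. The same applies to the constants implied by $\ll$ and $\asymp$. We let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with residue field $\F$. Valuations on extensions of $\Q_p$ satisfy $\val(p)=1$.

\subsection{Groups}
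Let $\fg:=\mathfrak{sl}_2(K)$, with standard basis $\se,\sh,\sff$, and $\fg_0:=\mathfrak{sl}_2(\cO_K)$. For a subspace $\fs\subset\fg$ put $\fs_0:=\fs\cap\fg_0$. For $i,j\in\Z$ and $a\ge2$ set
$$U_i^+:=\exp(p^i\cO_K\se),\quad U_j^-:=\exp(p^j\cO_K\sff),\quad T_a:=\exp(p^a\cO_K\sh),\quad H_a:=\exp(p^a\fg_0)=U_a^+T_aU_a^-.$$
Conjugation by $\mathsf t:=\mathrm{diag}(p,p^{-1})$ changes $(i,j)$ to $(i+2,j-2)$ and fixes $T_a$.

The trace identifies $\fg^*:=\mathrm{Hom}_{\Q_p}(\fg,\Q_p)$ with $\mathrm{Hom}_K(\fg,K)$. On this space we have the $K$-valued quadratic form
$$Q(\xi):=\xi(\sh)^2+4\xi(\se)\xi(\sff).$$
For $\alpha\in K$ put $Q_\alpha:=\tr_{K/\Q_p}(\alpha Q)\in\Sym^2_{\Q_p}\fg$, and let $\Omega_\alpha$ be its symmetrization in the enveloping algebra. On $\bigotimes_{\tau:K\to\overline\Q_p}\Sym^{k_\tau-1}$, the element $\Omega_\alpha$ acts by $\sum_\tau\tau(\alpha)(k_\tau^2-1)$.

\subsection{Iwasawa algebras}
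Fix $n_0\ge2$, and put $H:=H_{n_0}$, $\fh:=p^{n_0}\fg_0$ and $\Lambda:=\Z_p[[H]]$. Let $\fn$ be the maximal ideal of $\Lambda$. The ring $\gr_\fn\Lambda$ is a polynomial ring on the symbols of $p$ and of the elements $b_i:=\exp(X_i)-1$, where $X_1,\dots,X_{3d}$ is any basis of $\fh$. In particular the Artin--Rees lemma holds for $\fn$. For large $n$ we have
\begin{equation}\label{ideals}
h-1\in p^k\Lambda+\fn^{p^{n-n_0-k}}\quad(h\in H_n),\qquad\qquad\fn^{3dp^{n-n_0}}\subset p\Lambda+\sum_{h\in H_n}(h-1)\Lambda.
\end{equation}

\subsection{Periods}
Let $\mathbf C$ be a complete algebraically closed nonarchimedean field of characteristic $p$. Let $B$ be the completion of $W(\cO_{\mathbf C})[1/p]$ for the Gauss valuations
$$w_s\Big(\sum p^i[x_i]\Big):=\inf_i\big(i+s\val(x_i)\big),\qquad s>0.$$
We use two facts from \cite{FF}. The map $\log[\,\cdot\,]:1+\fm_{\mathbf C}\to B^{\varphi=p}$ is $\Q_p$-linear and injective. For $L/\Q_p$ finite, $L\otimes_{\Q_p}B$ is a finite product of domains which are permuted transitively by $\varphi$.

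\begin{lemma}\label{domain}
The product of two nonzero elements of $L\otimes B^{\varphi=p}$ is nonzero. An anisotropic binary quadratic form over $L$ has no nontrivial zero with coordinates in $L\otimes B^{\varphi=p}$.
\end{lemma}

\begin{proof}
A nonzero eigenvector of $\varphi$ is nonzero in every factor of $L\otimes B$, which gives the first claim. An anisotropic form is a multiple of $(x+\beta y)(x+\overline\beta y)$, with $\beta$ quadratic over $L$. At a zero, one of the two factors vanishes, by the first claim for $L(\beta)$. Hence $x=y=0$.
\end{proof}

\section{Supports}\label{sec:supp}

\subsection{Growth rates}

Let $A:=\Z_p[\fg]$ be the group ring of the abstract additive group $\fg$, with basis $(\delta_Y)_{Y\in\fg}$. The ring $\overline A:=A/p$ is perfect, so $A/p^k=W_k(\overline A)$, and each $\delta_Y$ is a Teichm\"uller element. For $f=\sum c_Y\delta_Y\in A$ and $N$ large, put
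$$f_N:=\sum c_Y\exp(p^NY)\in\Lambda.$$
Let $X$ be a finitely generated $\Lambda$-module killed by a power of $p$. For an operator $\lambda$ on $X$ and for $f\in A$, define
$$\ord_X(\lambda):=\sup\{j:\lambda\fn^iX\subset\fn^{i+j}X\text{ for all }i\ge0\},\qquad\nu_X(f):=\liminf_{N\to\infty}p^{-N}\ord_X(f_N)\in[0,\infty].$$
Growth rates of a similar kind are used by Ardakov \cite{Ard}.

By the Campbell--Hausdorff formula and \eqref{ideals}, for fixed $f,g,k$ we have
\begin{equation}\label{BCH}
(fg)_N-f_Ng_N\in p^k\Lambda+\fn^{p^{2N-c}}.
\end{equation}
Hence $\nu_X(fg)\ge\nu_X(f)+\nu_X(g)$. Clearly $\nu_X(f+g)\ge\min(\nu_X(f),\nu_X(g))$. By Artin--Rees, $\nu_{X'}\ge\nu_X$ for every subquotient $X'$ of a power of $X$. If $pX=0$, then $\nu_X$ is a function on $\overline A$, and
\begin{equation}\label{power}
\nu_X(f^p)=p\,\nu_X(f),
\end{equation}
because $(f^p)_N=f_{N+1}$ modulo $p$.

A \emph{point} is a continuous homomorphism $y:\fg\to1+\fm_{\mathbf C}$, for some $\mathbf C$. It gives ring homomorphisms $\overline A\to\cO_{\mathbf C}$ and $A\to W(\cO_{\mathbf C})$, both written $f\mapsto f(y)$. It also gives a linear form
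$$\ell_y:=\log[y(\cdot)]\in\fg^*\otimes_{\Q_p}B^{\varphi=p}.$$

\begin{defn}
A point $y$ is \emph{nilpotent} if $Q(\ell_y)=0$ in $K\otimes B$. If $pX=0$, we say that $y$ lies in $\Supp X$ if $\val(f(y))\ge\nu_X(f)$ for all $f\in\overline A$. We say that $X$ has \emph{nilpotent support} if all such points are nilpotent.
\end{defn}

\begin{lemma}\label{null}
Suppose $pX=0$. Let $\fs\subset\fg$ be a $\Q_p$-subspace, and let $f\in\overline A$ vanish at every point of $\Supp X$ which is trivial on $\fs$. Then for every real number $\kappa$ we can write $f=\sum_ig_i(\delta_{Y_i}-1)+f'$, with $g_i\in\overline A$, $Y_i\in\fs$ and $\nu_X(f')>\kappa$.
\end{lemma}

\begin{proof}
Give $\F_p[\fg/\fs]$ the quotient of the ring seminorm $p^{-\nu_X}$. Frobenius is bijective on $\overline A$ and on $\F_p[\fg/\fs]$. So by \eqref{power} the quotient seminorm satisfies $|g^p|=|g|^p$, and it equals its spectral seminorm. By \cite[Thm.~1.3.1]{Ber}, the spectral seminorm is the supremum of the bounded multiplicative seminorms. Each of these comes from a point of $\Supp X$ trivial on $\fs$. (Continuity holds because $\nu_X(\delta_Y-1)\ge p^{j-n_0}$ for $Y\in p^j\fg_0$.) Thus the image of $f$ has seminorm $0$, which is the assertion.
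\end{proof}

\subsection{Equations from characteristic zero}

\begin{lemma}\label{teich}
Suppose that $p\overline X=0$ and that $X$ has a finite filtration by submodules whose graded pieces are subquotients of powers of $\overline X$. Then $\nu_X([f])\ge\nu_{\overline X}(f)$ for all $f\in\overline A$.
\end{lemma}

\begin{proof}
Let $0=X_0\subset\dots\subset X_l=X$ be the filtration. Take $e$ large and let $g\in A$ lift $f^{1/p^e}$. Then $g^{p^e}\equiv[f]$ modulo $p^l$. Suppose $m\le\ord_{\overline X}(g_N)$. By Artin--Rees, $g_N$ raises the induced filtration on each $X_j/X_{j-1}$ by $m-c$. Therefore
$$g_N(\fn^iX\cap X_j)\subset(\fn^{i+m-c}X\cap X_j)+(\fn^iX\cap X_{j-1}).$$
Iterating gives $\ord_X(g_N^{p^e})\ge(p^e-l)(m-c)$. By \eqref{BCH} and \eqref{power}, we get $\nu_X([f])\ge(1-lp^{-e})\nu_{\overline X}(f)$. Now let $e\to\infty$.
\end{proof}

Given $Y_i,Y_i'\in\fh$, we associate with the expression $\sum_iY_iY_i'\in\Sym^2\fg$ the second difference
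\begin{equation}\label{Phi}
\Phi:=\sum_i(\delta_{Y_i}-1)(\delta_{Y_i'}-1)\in A.
\end{equation}

\begin{propn}\label{witt}
Let $M$ be a finitely generated $p$-torsion-free $\Lambda$-module, with a commuting action of a noetherian local $\Z_p$-algebra $(R,\fm_R)$, where $p\in\fm_R$. Suppose that
$$\nu_{M/(p^k,\fm_R^a)M}(\Phi)\ge\epsilon p^{-2k/5}\qquad\text{for all }k,a\ge1.$$
Then $\sum_i\ell_y(Y_i)\ell_y(Y_i')=0$ for every $y\in\Supp(M/\fm_RM)$.
\end{propn}

\begin{proof}
Put $\overline X:=M/\fm_RM$, and write $\Phi=\sum_{j\ge0}p^j[f_j]$ in $W(\overline A)$. Fix $k$ and put $\eta:=\epsilon p^{-2k/5}$. We show by induction that $\nu_{\overline X}(f_j)\ge\eta$ for $j<k$.

Let $X:=M/(p^{j+1},\fm_R^a)M$. Lemma \ref{teich}, applied to the $\fm_R$-adic filtration, gives $\nu_X([f_{j'}])\ge\eta$ for $j'<j$. With the hypothesis, this gives $\nu_X(p^j[f_j])\ge\eta$. Artin--Rees for $p^jX\subset X$ then gives $\nu_{p^jX}(f_j)\ge\eta$. The action of $R$ commutes with the noetherian ring $\Lambda$, so Artin--Rees also holds for $\fm_R$. Thus $p^jM\cap\fm_R^aM\subset p^j\fm_RM$ for large $a$. For such $a$, the module $p^jX$ surjects onto $p^jM/p^j\fm_RM\cong\overline X$. This completes the induction.

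Let $y\in\Supp\overline X$. After changing $\epsilon$, we have $\val(f_j(y))\ge\epsilon p^{-2j/5}$ for all $j$. Hence
$$w_s\big(p^{-2t}\varphi^t\Phi(y)\big)\ge\inf_j\big(j-2t+s\epsilon p^{t-2j/5}\big)\ge\min\big(t/4,\ s\epsilon p^{t/10}-2t\big),$$
as one sees by separating $j\ge9t/4$ from $j<9t/4$. So $p^{-2t}\varphi^t\Phi(y)\to0$ in $B$. On the other hand $p^{-t}([y(Y)]^{p^t}-1)\to\ell_y(Y)$, so the same sequence tends to $\sum_i\ell_y(Y_i)\ell_y(Y_i')$.
\end{proof}

\subsection{Polynomial functions}

Let $\mathcal P_n$ be the set of $\Z_p$-valued functions on $H$ which are polynomials over $\Q_p$, of degree at most $n/2$, in the entries of $\mathrm{Ad}(g)\in\mathrm{End}_{\Q_p}(\fg)$. It is stable under left and right translation. Let $J_n\subset\Lambda$ be its annihilator, so that $\Lambda/J_n$ is the $\Z_p$-dual of $\mathcal P_n$. For a finite free $\Lambda$-module $M$, put $M_n:=M/J_nM$. This is a lattice in an algebraic representation of $\mathrm{Res}_{K/\Q_p}\mathrm{PGL}_2$.

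\begin{lemma}\label{poly}
\leavevmode
\begin{enumerate}
\item We have $\fn^{3d(n+1)}\subset J_n+p\Lambda$.
\item If $n\le p^l$, then $p^l\fh$ preserves $M_n$.
\item If $n\ge Ckm$, then $J_n\subset p^k\Lambda+\fn^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $\se$, $\sff$, $\sh+\se-\sff$ are nilpotent, so we may choose the basis $(X_i)$ of $\fh$ to consist of nilpotent matrices. Along each one-parameter group $\exp(\Z_pX_i)$, an element of $\mathcal P_n$ is a polynomial of degree at most $n$. Hence $b_i^{n+1}\in J_n$, which gives (1). Also $X_i$ acts on $M_n$ as $\sum_{j\le n}(-1)^{j-1}b_i^j/j$, which gives (2).

For (3) we compare two charts $H\cong\Z_p^{3d}$. The first is $g=\prod\exp(x_iX_i)\mapsto x$. The second, written $x'$, consists of the $\Z_p$-coordinates of
$$p^{-n_0}\big((g_{11}^2-1)/2,\ g_{11}g_{12},\ g_{11}g_{21}\big)\in\cO_K^3.$$
These are affine functions of $\mathrm{Ad}(g)$. The map $x\mapsto x'$ is polynomial over $\Z_p$ and congruent modulo $p$ to a linear isomorphism. It therefore preserves the space of functions analytic on each ball of radius $p^{-l}$, together with its norm.

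By Amice's theorem \cite{Ami}, the functions $\prod_i\lfloor\beta_i/p^l\rfloor!\binom{x_i}{\beta_i}$ form an orthonormal basis of that space, and likewise with $x'$. Take $m\le p^l<pm$ and $|\beta|<m$. Then $\binom x\beta$ has norm $1$. So it is congruent modulo $p^k$ to a $\Z_p$-combination of functions $\binom{x'}{\beta'}$ with all $\beta_i'<kp^{l+1}$, and these lie in $\mathcal P_n$. The coefficient of $b^\beta$ in a measure is its value on $\binom x\beta$, and (3) follows.
\end{proof}

\subsection{Casimir pairs}

\begin{defn}\label{pair}
A \emph{Casimir pair} $(M,R)$ consists of a nonzero finite free $\Lambda$-module $M$ and a complete noetherian local $\Z_p$-algebra $R$ with finite residue field, acting faithfully and continuously on $M$ by $\Lambda$-endomorphisms. We require that for each $\alpha\in\cO_K$ there are $t_0$ and elements $z_N\in R$ such that
$$(p^{2N}\Omega_\alpha-z_N)M_{p^{N-t}}\subset p^{3t}M_{p^{N-t}}\qquad\text{for all }N\ge t\ge t_0.$$
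\end{defn}

Since $M/\fn M$ is finite, we have
\begin{equation}\label{mn}
\fm_R^{ci}M\subset\fn^iM\qquad(i\ge0).
\end{equation}
This does not use the condition on $\Omega_\alpha$.

\begin{propn}\label{casimir}
Let $(M,R)$ be a Casimir pair. Take $\alpha\in\cO_K$ divisible enough by $p$ that $Q_\alpha=\sum_iY_iY_i'$ with $Y_i,Y'_i\in\fh$, and define $\Phi$ by \eqref{Phi}. Then
\begin{equation}\label{Phiz}
\liminf_{N\to\infty}p^{-N}\ord_{M/p^k}(\Phi_N-z_N)\ge\epsilon p^{-2k/5}\qquad(k\ge1).
\end{equation}
Moreover $M/\fm_RM$ has nilpotent support.
\end{propn}

\begin{proof}
Given $k$, put $t:=t_0+\lceil k/3\rceil+1$ and $n:=p^{N-t}$. By Lemma \ref{poly}(2), the operators $p^NY_i$ and $p^NY_i'$ are divisible by $p^t$ on $M_n$. Expanding the exponentials, we find
$$\Phi_N\equiv p^{2N}\Omega_\alpha\equiv z_N\pmod{p^{3t-2}}$$
on $M_n$. By Lemma \ref{poly}(3),
$$(\Phi_N-z_N)M\subset(p^k\Lambda+\fn^m)M,\qquad m:=\lfloor p^{N-t}/(Ck)\rfloor.$$
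As $z_N$ commutes with $\Lambda$ and $M$ is free, it follows that $[\Phi_N,\Lambda]\subset p^k\Lambda+\fn^m$. The Leibniz rule gives $[\Phi_N,\fn^i]\subset p^k\Lambda+\fn^{m+i-1}$. Therefore $\ord_{M/p^k}(\Phi_N-z_N)\ge m-1$. Since $1/3<2/5$, we obtain \eqref{Phiz}.

On each fixed $M_n$ the operators $z_N$ tend to $0$. Also $\bigcap_nJ_nM=0$, and $R$ is compact and acts faithfully. Hence $z_N\to0$ in $R$, so $z_N$ kills $M/\fm_R^aM$ for large $N$. Proposition \ref{witt} now shows that $Q_\alpha(\ell_y)=0$ on $\Supp(M/\fm_RM)$. The elements $\alpha$ considered span $K$ over $\Q_p$, so $Q(\ell_y)=0$.
\end{proof}

\section{Propagation of invariance}\label{sec:prop}

In this section and the next, $\pi$ is any admissible smooth representation of $\SL_2(K)$ over $\F$ whose dual $\pi^\vee$ has nilpotent support. We write $V(i,a,j)$ for the space of vectors of $\pi$ fixed by $U_i^+$, $T_a$ and $U_j^-$. We often use the inequality
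\begin{equation}\label{index}
\dim\pi^{U'}\le[U:U']\dim\pi^U
\end{equation}
for an open subgroup $U'$ of a pro-$p$ group $U$.

\subsection{From points to vectors}

\begin{lemma}\label{vector}
Let $\fs\subset\fg$ be a subspace, and let $f\in\overline A$ vanish at all nilpotent points which are trivial on $\fs$. Then there is $c$ such that, for $N\ge c+2$, the element $f_N$ kills every $\phi\in\pi^{H_N}$ fixed by $\exp(p^{N-c}\fs_0)$.
\end{lemma}

\begin{proof}
Let $g\mapsto\check g$ be the involution $\delta_Y\mapsto\delta_{-Y}$, so that $\check g_N$ on $\pi^\vee$ is the transpose of $g_N$ on $\pi$. The element $\check f$ satisfies the same hypothesis as $f$. Lemma \ref{null} therefore gives
$$f=\sum_ig_i(\delta_{Y_i}-1)+f',\qquad Y_i\in\fs,\quad\nu_{\pi^\vee}(\check f')>3d.$$
For large $N$ we have $\check f'_N\pi^\vee\subset\fn^{3dp^N}\pi^\vee$, so $f'_N$ kills $\pi^{H_N}$ by \eqref{ideals}. Similarly, by \eqref{BCH}, the element $(g_i(\delta_{Y_i}-1))_N$ acts on $\pi^{H_N}$ as $(g_i)_N(\exp(p^NY_i)-1)$. This kills $\phi$ once $c$ is large.
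\end{proof}

\subsection{Transverse subspaces}

Call a $K$-subspace $\fs\subset\fg$ \emph{transverse} if it is either the Lie algebra of an elliptic torus, or a plane $K\sh+K(\alpha\se+\beta\sff)$ with $\alpha\beta\ne0$.

\begin{propn}\label{elliptic}
If $\fs$ is transverse, there is $c$ such that, for all $a\ge2$, every vector of $\pi$ fixed by $\exp(p^a\fs_0)$ is fixed by $H_{a+c}$. Moreover $\dim\pi^{H_a}\ll p^{da}$.
\end{propn}

\begin{proof}
Let $y$ be a nilpotent point trivial on $\fs$. The form $Q$ is anisotropic on the annihilator of $\fs$, which has dimension at most $2$ over $K$. By Lemma \ref{domain}, $\ell_y=0$, so $y$ is trivial. We may thus apply Lemma \ref{vector} to $\delta_Y-1$, for $Y$ in a $\Z_p$-basis of $p^{-1}\fg_0$. It shows that if $N\ge a+c$, then a vector fixed by $\exp(p^a\fs_0)$ and $H_N$ is fixed by $H_{N-1}$. The first claim follows by descending induction.

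Now take $\fs$ elliptic, and put $S_a:=\exp(p^a\fs_0)\cong\Z_p^d$. By the first claim and admissibility, $\pi^{S_2}$ is finite-dimensional. By \eqref{index},
$$\dim\pi^{H_a}\le\dim\pi^{S_a}\le p^{d(a-2)}\dim\pi^{S_2}.\qedhere$$
\end{proof}

Admissibility over a ramified torus, and its use to bound the dimension, are due to Zhao \cite{Zhao}, who assumes a graded Casimir condition.

\subsection{The split torus}

For integers $r,s\ge1$ and $g\ge2(r+s)$, consider the following statement.

\smallskip
\noindent$\mathrm S(r,s,g)$: \emph{if $a\ge2$, $i+j\ge2a+g$ and $\phi\in V(i,a,j)$, then $(u-1)(w-1)\phi=0$ for all $u\in U^+_{i-r}$ and $w\in U^-_{j-s}$.}
\smallskip

If $u=\exp(x\se)$ and $w=\exp(x'\sff)$ are as in this statement, then
$$u^{-1}w^{-1}uw=\begin{pmatrix}1+xx'+x^2x'^2&x^2x'\\-xx'^2&1-xx'\end{pmatrix}\in U_i^+T_aU_j^-,$$
because $\val(xx')\ge\max(a,r,s)$. So $uw\phi=wu\phi$, and the two unipotent groups play symmetric roles.

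\begin{lemma}\label{amplify}
There is $g_0$ such that $\mathrm S(r,r,g_0+5r^2)$ holds for all $r\ge3$.
\end{lemma}

\begin{proof}
By Lemma \ref{domain}, a nilpotent point trivial on $K\sh$ is trivial on $K\se$ or on $K\sff$. So Lemma \ref{vector} applies to $\fs=K\sh$ and $(\delta_{x\se}-1)(\delta_{x'\sff}-1)$, where $x$ and $x'$ run over representatives of $p^{-5}\cO_K/\cO_K$. In the statement $\mathrm S$ we may conjugate by a power of $\mathsf t$ so that $|i-j|\le2$. Taking $N=\max(i,j)$, we obtain $\mathrm S(3,3,g_0)$ for some $g_0$.

We claim that $\mathrm S(r,s,g)$ implies $\mathrm S(2r,s-1,g+2r+2s)$ when $s\ge2$. Let $\phi\in V(i,a,j)$ with $i+j\ge2a+g+2r+2s$. Let $w\in U^-_{j-s}$, and put $\psi:=(w-1)^{p-1}\phi$. This vector is a linear combination of vectors $(w^k-1)\phi$, so it is fixed by $U^+_{i-r}$. It is also fixed by $U_j^-$, and by $T_{a+s}$, which centralizes $U^-_{j-s}/U^-_j$. Apply $\mathrm S(r,s,g)$ to $\psi\in V(i-r,a+s,j)$. We find that
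$$(w-1)\psi=(w^p-1)\phi$$
is fixed by $U^+_{i-2r}$. Every element of $U^-_{j-s+1}$ is of the form $w^p$, so the claim holds.

Apply the claim, and then the symmetric claim. We see that $\mathrm S(r,r,g)$ implies $\mathrm S(2r-1,2r-2,g+10r)$. For $r\ge3$ this implies $\mathrm S(r+1,r+1,g+10r)$, and the lemma follows by induction.
\end{proof}

In the next result nothing is assumed about the action of the lower unipotent subgroup on $\phi$.

\begin{propn}\label{unipotent}
There is $c$ with the following property. Let $a\ge2$ and $i\in\Z$, and let $\phi\in\pi$ be fixed by $U_i^+T_a$. Then $(u-1)\phi\in V(i,a,2a+c-i)$ for every $u\in U^+_{i-1}$. Consequently
\begin{equation}\label{increment}
\dim\big(\pi^{U_i^+T_a}/\pi^{U_{i-1}^+T_a}\big)\ll p^{da}.
\end{equation}
\end{propn}

\begin{proof}
The group ring of $\exp(K\se)$ over $\F_p$ is perfect. So we may define
$$\phi_x:=(u-1)^x\phi\qquad(x\in\Z[1/p],\ x\ge0).$$
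For $r\ge3$ put $j_r:=2(a+r)+g_0+5r^2-i$. We have $(u-1)^{p^{1-r}}=u^{p^{1-r}}-1$, where $u^{p^{1-r}}\in U^+_{i-r}$. Thus, for $x\in p^{1-r}\Z$, the vector $\phi_x$ is fixed by $U_i^+$ and $T_{a+r}$. Lemma \ref{amplify} gives:

\smallskip
\noindent$(*)$ \emph{if $x\in p^{1-r}\Z$, $j\ge j_r$ and $\phi_x$ is fixed by $U_j^-$, then $\phi_{x+p^{1-r}}$ is fixed by $U^-_{j-r}$.}
\smallskip

Put $x_r:=17p^{2-r}$. We show by descending induction that $\phi_{x_r}$ is fixed by $U^-_{j_r}$ for all $r\ge3$. For large $r$, the vector $\phi_0=\phi$ is fixed by $U^-_{j_r}$ by smoothness, and the assertion follows from $(*)$. Suppose it holds for $r+1$. Then $x_{r+1}\in p^{1-r}\Z$, and we pass from $x_{r+1}$ to $x_r$ in $17(p-1)\ge17$ steps of size $p^{1-r}$. By $(*)$, each step lowers the index $j$ by $r$ until $j_r$ is reached, and later steps preserve invariance under $U^-_{j_r}$. Since $j_{r+1}-j_r=10r+7\le17r$, the assertion holds for $r$.

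Now $x_7<1$. Further applications of $(*)$ with $r=7$ show that $\phi_1=(u-1)\phi$ is fixed by $U^-_{j_7}$. It is clearly fixed by $U_i^+T_a$, so the first claim holds.

Let $u_1,\dots,u_d$ generate $U^+_{i-1}/U_i^+$. The map $\phi\mapsto((u_k-1)\phi)_k$ embeds the quotient in \eqref{increment} into $V(i,a,2a+c-i)^d$. A translate of $V(i,a,2a+c-i)$ by a power of $\mathsf t$ lies in $\pi^{H_{a+c}}$. Proposition \ref{elliptic} now gives \eqref{increment}.
\end{proof}

\section{Upper and lower bounds}\label{sec:bounds}

We keep the hypotheses of Section \ref{sec:prop}. For the lower bounds we also assume
\begin{equation}\label{lower}
\dim\pi^{H_a}\gg p^{da}.
\end{equation}

\subsection{Neighbourhoods of the split torus}

\begin{propn}\label{split}
For $2\le a\le b$ we have $\dim\pi^{T_aH_b}\ll p^{da}(b-a+1)$. If \eqref{lower} holds, then the reverse estimate holds for all $b\ge a\ge c$.
\end{propn}

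\begin{proof}
Filter $\pi^{T_aH_b}=V(b,a,b)$ by the spaces $V(i,a,b)$ with $2a-b\le i\le b$. The smallest of these has a translate inside $\pi^{H_{a+1}}$. Each of the $2(b-a)$ successive quotients is bounded by \eqref{increment}. This gives the upper bound.

Let $m\ge1$ and $a\ge4m+2$. The space $V(a-4m,a,a)$ is a translate of $V(a-2m,a,a-2m)$. The latter is fixed by the elliptic group
$$\exp\big(p^{a-2m}\cO_K(\se+\varpi\sff)\big)\subset U^+_{a-2m}T_aU^-_{a-2m}.$$
By Proposition \ref{elliptic}, its dimension is at most $Cp^{d(a-2m)}$, with $C$ independent of $m$. Using \eqref{lower}, we fix $m$ such that
$$\dim V(a-4m,a,a)\le\tfrac12\dim\pi^{H_a}\qquad(a\ge4m+2).$$
For $0\le4mk\le b-a$, the translate $V_k:=V(a+4mk,a,a-4mk)$ of $\pi^{H_a}$ lies in $\pi^{T_aH_b}$. The sum $V_0+\dots+V_{k-1}$ is fixed by $U^+_{a+4m(k-1)}$. So it meets $V_k$ inside a translate of $V(a-4m,a,a)$. Each $V_k$ therefore adds at least $\frac12\dim\pi^{H_a}$ to the dimension of the sum, which gives the lower bound.
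\end{proof}

\subsection{Lattices}

Give $\fg$ the form $\langle X,Y\rangle:=\tr(XY)$.

\begin{lemma}\label{lattice}
There are a constant $c$ and finitely many ordered orthogonal $K$-bases $(Z_1,Z_2,Z_3)$ of $\fg$, each with $Z_1$ elliptic or in $K\sh$, with the following property. Every $\cO_K$-lattice in $\fg$ has an $\SL_2(K)$-conjugate $\fu$ such that
$$p^c\fu'\subset\fu\subset p^{-c}\fu',\qquad\fu'=\bigoplus_{i=1}^3p^{a_i}\cO_KZ_i,$$
for one of these bases and some integers $a_1\le a_2\le a_3$.
\end{lemma}

\begin{proof}
Given a lattice $\fu$, choose $Y_1\in\fu$ with $\val\langle Y_1,Y_1\rangle$ minimal. By polarization, $2\langle Y,Y_1\rangle\in\langle Y_1,Y_1\rangle\cO_K$ for all $Y\in\fu$. Hence $2\fu\subset\cO_KY_1\oplus(\fu\cap Y_1^\perp)$. Repeating this gives an orthogonal basis with $4\fu\subset\bigoplus\cO_KY_i\subset\fu$.

Write $Y_i=\lambda_iZ_i$, with $\langle Z_i,Z_i\rangle$ in a fixed set of representatives of the finite group $K^\times/K^{\times2}$. Put $a_i:=\lfloor\val\lambda_i\rfloor$, and reorder. The orthogonal bases with given norms form one orbit under $\mathrm O(\fg)=\pm\mathrm{PGL}_2(K)$, and hence finitely many orbits under $\SL_2(K)$. Finally, a split semisimple element is $\SL_2(K)$-conjugate into $K\sh$.
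\end{proof}

\subsection{The local theorem}

\begin{thm}\label{local}
Let $\pi$ be an admissible smooth representation of $\SL_2(K)$ over $\F$ whose dual has nilpotent support. Then the upper bound of Theorem \ref{main} and the conclusions of Theorem \ref{newforms} hold for $\pi$. If \eqref{lower} holds, then so does the lower bound of Theorem \ref{main}.
\end{thm}

\begin{proof}
We first record two facts about orbits. If $\fs$ is transverse, it lies in no Borel subalgebra, so it maps onto each tangent space of $\PP$. By the inverse function theorem and compactness, $\exp(p^a\fs_0)x\supset H_{a+c}x$ for all $x\in\PP$ and $a\ge2$. Thus the first claim of Proposition \ref{elliptic} also holds for $\pi_0:=C^\infty(\PP,\F)$. Next, on each of the two standard charts, $T_a$ acts on the coordinate by multiplication by $\exp(2p^a\cO_K)$. Counting orbits modulo $p^b$ according to the valuation of the coordinate gives
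$$\dim\pi_0^{T_aH_b}=|T_aH_b\backslash\PP|\asymp p^{da}(b-a+1)\qquad(2\le a\le b).$$

Let $U=\SL_2(K)\cap(1+\fJ)$. Fix a large integer $k$, independent of $U$, and put
$$U':=\SL_2(K)\cap(1+p^k\fJ)=\exp(\fu),\qquad\fu:=\fg\cap p^k\fJ.$$
The index of $U'$ in $U$ is at most $p^{4dk}$. By \eqref{index}, it suffices to prove the bounds for $U'$. After conjugation we may suppose that $\fu$ is as in Lemma \ref{lattice}. Write $a:=a_1$ and $b:=a_2$. Elements of $\fJ$ have integral trace, so $\langle\fu,\fu\rangle\subset p^{2k}\cO_K$ and $a\ge k-c$. Thus our choice of $k$ makes $a$ as large as we need.

If $Z_1$ is elliptic, then $\exp(p^{a+c}\cO_KZ_1)\subset U'\subset H_{a-c}$. Proposition \ref{elliptic} gives
$$\pi^{H_{a-c}}\subset\pi^{U'}\subset\pi^{H_{a+c}}.$$
If $Z_1\in K\sh$, then $\fs:=KZ_1+KZ_2$ is transverse. The group $U'$ contains $T_{a+c}$ and $\exp(p^{b+c}\fs_0)$, and is contained in $T_{a-c}H_{b-c}$. Proposition \ref{elliptic} gives
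$$\pi^{T_{a-c}H_{b-c}}\subset\pi^{U'}\subset\pi^{T_{a+c}H_{b+c}}.$$
The same inclusions hold for $\pi_0$. The constants are uniform, since only finitely many bases occur. Both bounds now follow by comparing Proposition \ref{split} with the orbit count above.

We turn to newforms. Put $\pi^\chi_{i,\infty}:=\bigcup_j\pi^\chi_{i,j}$. The character $\chi$ is trivial on the pro-$p$ group $T_2$, so $\pi^\chi_{i,\infty}/\pi^\chi_{i-1,\infty}$ is finite-dimensional by \eqref{increment}. Hence $\pi^\chi_{i,j-1}$ surjects onto it for large $j$, and then $\pi^\chi_{i,j}=\pi^\chi_{i-1,j}+\pi^\chi_{i,j-1}$. Translation by $\mathrm{diag}(\varpi,\varpi^{-1})$ reduces us to $i\in\{0,1\}$, so it suffices that $i+j$ be large. The same translation gives
$$\dim\pi^\chi_{0,n+2}-\dim\pi^\chi_{0,n}=\dim(\pi^\chi_{2,n}/\pi^\chi_{0,n}),$$
which equals $\dim(\pi^\chi_{2,\infty}/\pi^\chi_{0,\infty})$ for large $n$.
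\end{proof}

\section{Global applications}\label{sec:global}

\subsection{Setup}

We return to the eigenspace $\pi$ of the introduction. Put $\mathcal Y:=\mathbb G(F^+)\backslash\mathbb G(\mathbb A_{F^+}^\infty)/\mathsf K^v$. The algebra $\mathbb T$ contains the central translations by uniformizers at almost all split places. By Hilbert's Theorem 90 and Chebotarev's theorem, the adelic centre therefore acts on $\pi$ by a character.

Choose a small open pro-$p$ subgroup $Z$ of the centre of $\mathbb G(K)$; it acts trivially on $\pi$. We take $Z$ small enough, and $n_0$ large enough, that the open subgroup $H\times Z$ acts freely on $\mathcal Y$. It has finitely many orbits. Let $\Pi^\circ:=C(\mathcal Y/Z,\cO)_\fm$, let $\Pi:=\Pi^\circ[1/p]$, and let $M$ be the $\cO$-dual of $\Pi^\circ$. Then $M$ is a nonzero finite free $\Lambda$-module. Let $R$ be the closure of the image of $\mathbb T$ in $\mathrm{End}_\Lambda(M)$. We have $\pi^\vee=M/\fm_RM$.

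We use the following standard facts. The dual of $M_n[1/p]$ consists of locally algebraic vectors, and hence of classical automorphic forms. The unramified Hecke operators act semisimply on it. An eigensystem $x$ occurring in weight $\bigotimes_\tau\Sym^{k_\tau-1}$ has a semisimple Galois representation $\rho_x:\Gamma_F\to\GL_2(\overline\Q_p)$. This representation is de Rham at a place $w\mid v$, and its two Hodge--Tate weights at an embedding above $\tau$ differ by $k_\tau$ (base change \cite{Rog} and \cite{CH}). The $\rho_x$ glue to a continuous determinant of dimension $2$ with values in the closed subalgebra of $R$ generated by the unramified operators \cite{Che}. That subalgebra is noetherian, and hence so is $R$.

\subsection{Growth of invariants}

\begin{propn}\label{global}
The pair $(M,R)$ is a Casimir pair.
\end{propn}

\begin{proof}
Fix $\tau$, and apply Proposition \ref{sen} to the determinant restricted to $\Gamma_{F_w}$. Let $n=p^{N-t}$. By \eqref{mn} and Lemma \ref{poly}(1), we have $\fm_R^{Cn}M_n\subset pM_n$. So for large $t$, every eigensystem on $M_n$ satisfies the hypothesis of that proposition. Moreover the term $p^{-j}r_{N,j}$ is divisible by $p^{3tj}$ on $M_n$. The series $\sum_jp^{-j}r_{N,j}$ therefore converges in $\mathrm{End}(M_n)$, and is congruent to $r_{N,0}$ modulo $p^{3t}$. Its sum is semisimple, so it is the operator acting by $p^{2N+c}k_\tau^2$ in weight $(k_\tau)_\tau$.

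The divisibility of the terms with $j\ge1$ grows exponentially in $t$, so these congruences persist after a bounded shift of $N$. Since $\Omega_\alpha$ acts by $\sum_\tau\tau(\alpha)(k_\tau^2-1)$, the elements
$$z_N:=\sum_\tau\tau(\alpha)\big(p^cr^{(\tau)}_{N-c,0}-p^{2N}\big)$$
satisfy Definition \ref{pair}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{newforms}]
By Propositions \ref{global} and \ref{casimir}, $\pi^\vee$ has nilpotent support. By Theorem \ref{local}, it remains to check \eqref{lower}. We do this by the usual comparison with classical forms.

The space $\Pi^{H_a}$ contains the regular representation of $H/H_a$. So the smooth vectors of $\Pi$, which form a semisimple representation of $\mathbb G(K)$, have an infinite-dimensional irreducible summand $\Pi_0$. After enlarging $\cO$, we may choose a copy of $\Pi_0$ on which $\mathbb T$ acts by a character lifting $\fm$. The lattice $\Pi_0^{H_a}\cap\Pi^\circ$ is saturated in $\Pi^\circ$, so its reduction embeds in $\pi^{H_a}$. Finally, $\dim\Pi_0^{H_a}\gg p^{da}$ for large $a$. This holds for infinite-dimensional irreducible representations of $\GL_2(K)$ in characteristic zero \cite{Cas2}. It therefore holds for the constituents of their restrictions to $\SL_2(K)$, which are finite in number and conjugate.
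\end{proof}

\begin{rmk}
When $F^+$ has several $p$-adic places, the representation studied in the body of \cite{KM} also involves Serre weights at the places other than $v$. It embeds in a finite sum of copies of an eigenspace of smaller level, so its dual has nilpotent support. It satisfies \eqref{lower} by \cite{KM}. Theorem \ref{local} thus applies to it as well.
\end{rmk}

\subsection{General compact open subgroups}

\begin{proof}[Proof of Theorem \ref{sharp}]
Put $d':=d/2$. A bar denotes the conjugation of $M_2(K)=D\otimes_{K'}K$ which fixes $D$. Choose $\theta\in K^\times$ with $\overline\theta=-\theta$. Let $\fs$ be the trace zero part of $D$, so that $\fg=\fs\oplus\theta\fs$. By \eqref{index} we may take $S=\exp(\fs\cap\fh)$.

The algebra $\fs$ has no solvable $K'$-subalgebra of dimension greater than $1$. So it meets each Borel subalgebra of $\fg$ in at most a $K'$-line, and maps onto each tangent space of $\PP$. The orbits of $S$ are therefore open, and finite in number.

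Suppose that $\pi^S$ is finite-dimensional. Let $I_S$ be the augmentation ideal of $S$. By Nakayama's lemma, $M$ is finitely generated over $R[[S]]$, and $M_S:=M/I_SM$ is finitely generated over $R$. Let $R'$ be the image of $R$ in $\mathrm{End}(M_S)$, and let $M'$ be the largest $p$-torsion-free quotient of $M\otimes_RR'$. We bound the size of $M'$ from both sides and obtain a contradiction.

\smallskip
\emph{Step 1: we have $\fn^{Ci}M\subset\fm_R^iM+I_SM$ for all $i$.}
The submodule $(\fm_R,I_S)^2M$ is closed of finite index, and hence open. Choose $b$ such that it contains $(h-1)M$ for all $h\in H_b$. Let $\mathfrak M$ be the maximal ideal of $R[[SH_b]]$. The ring $\gr_{\mathfrak M}R[[SH_b]]$ is commutative, because commutators in $SH_b$ are $p^2$-th powers. For $h\in H_b$, the degree one symbol of $h-1$ kills $\gr^0_{\mathfrak M}M$, and hence all of $\gr_{\mathfrak M}M$. Thus
$$\mathfrak M^iM\subset\fm_R^iM+I_SM+\mathfrak M^{i+1}M.$$
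Iterating, and using that $\fm_R^iM+I_SM$ is closed, we may drop the last term. Finally $\fn^{Ci}M\subset\mathfrak M^iM$, by \eqref{ideals} and the normality of $H_b$.

\smallskip
\emph{Step 2: the form $Q':=\tr_{K/K'}(\theta Q)$ vanishes at $\ell_y$ for all $y\in\Supp(M'/p)$.}
Let $\alpha\in\theta K'$ be sufficiently divisible by $p$. The form $Q$ is $K'$-valued on the annihilator of $\fs$ in $\fg^*$, so $Q_\alpha$ vanishes there. We may therefore write $Q_\alpha=\sum Y_iY_i'$ with $Y_i\in\fs\cap\fh$ and $Y_i'\in\fh$. By \eqref{BCH}, \eqref{Phiz} and Step 1, for each $k$ and all large $N$,
$$z_NM_S\subset(p^k,\fm_R^m)M_S,\qquad m:=\lfloor\epsilon p^{N-2k/5}\rfloor.$$
The ring $R'$ embeds in a finite power of $M_S$. Apply Artin--Rees to this embedding, first for the ideal $(p)$, and then modulo $p^k$ for $\fm_R$. We find that the image of $z_N$ lies in $(p^{k-c},\fm_R^{m-c_k})R'$, where $c$ is independent of $k$ and $c_k$ is independent of $N$.

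By \eqref{mn} and \eqref{Phiz}, it follows that $\nu_{M'/p^k}(\Phi)\ge\epsilon p^{-2k/5}$ for all $k$, with a smaller $\epsilon$. Proposition \ref{witt}, applied to $M'$ and the ring $\Z_p$, gives $Q_\alpha(\ell_y)=0$. Now vary $\alpha$.

\smallskip
\emph{Step 3: the module $X:=M'/p$ has dimension at most $4d'$.}
The form $Q'$ is nondegenerate in six variables over $K'$, so it has an anisotropic plane. Let $\fr\subset\fg$ be the annihilator of that plane; then $\dim_{\Q_p}\fr=4d'$. By Step 2 and Lemma \ref{domain}, any point of $\Supp X$ trivial on $\fr$ is trivial. Let $Y$ run over a basis of a complement of $\fr\cap\fh$ in $\fh$. Lemma \ref{null} gives
$$\delta_Y-1=\sum_i(\delta_{Y_i}-1)g_i+f',\qquad Y_i\in p^{-c}(\fr\cap\fh),\quad\nu_X(f')>6d.$$
Take $b>c$, and consider the uniform group $H':=\exp(p^b(\fr\cap\fh)+p^{2b}\fh)$. Let $\fn'$ be the maximal ideal of $\F_p[[H']]$. For large $N$ we have
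$$(\delta_{Y_i}-1)_N\in\fn'^{\,p^{N-b-c}},\qquad f_N'X\subset\fn^{6dp^N}X\subset\fn'^{\,2p^{N-2b}}X.$$
Using \eqref{BCH}, we deduce that $(\exp(p^{2b}Y)-1)^{p^{N-2b}}$ maps $X$ into $\fn'^{\,2p^{N-2b}}X$. So the symbols of the $2d'$ elements $\exp(p^{2b}Y)-1$ act nilpotently on $\gr_{\fn'}X$. This module is therefore finite over a polynomial ring in the remaining $4d'$ variables. By \cite[Prop.~2.18]{EP},
\begin{equation}\label{small}
\mathrm{rank}_{\Z_p}M'_{H_n}\le\dim_{\F_p}X_{H_n}\ll p^{4d'n}.
\end{equation}

\smallskip
\emph{Step 4: a lower bound.}
The dual of $M'[1/p]$ is the subspace of $\Pi$ killed by $\ker(R\to R')$. It is $H$-stable and contains $\Pi^S$. Let $\sigma$ run over the irreducible $\overline\Q_p$-representations of $H/H_n$, and put $m_\sigma:=\dim\sigma^S$. Since $\Pi^{H_n}$ contains the regular representation, the Cauchy--Schwarz inequality gives
$$\mathrm{rank}_{\Z_p}M'_{H_n}\ge\sum_{m_\sigma\ne0}(\dim\sigma)^2\ge\frac{(\sum m_\sigma\dim\sigma)^2}{\sum m_\sigma^2}=\frac{[H:SH_n]^2}{|S\backslash H/SH_n|}.$$
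The numerator is $\asymp p^{6d'n}$.

The map $gS\mapsto\theta^{-1}\log(g\overline g^{-1})$ is an $S$-equivariant analytic open immersion of the compact manifold $H/S$ into $\fs$. So the denominator is at most a constant times the number of adjoint $S$-orbits on $\fs_0/p^n\fs_0$. There are $\ll p^{3d'(n-j)}$ elements of this group which are exactly divisible by $p^j$. Every nonzero element of $\fs$ has centralizer of dimension $d'$, so by compactness each of these elements has an orbit of size $\gg p^{2d'(n-j)}$. Summing over $j$, we see that the denominator is $\ll p^{d'n}$.

Hence $\mathrm{rank}_{\Z_p}M'_{H_n}\gg p^{5d'n}$, which contradicts \eqref{small}.
\end{proof}

\appendix

\section{A lemma on Sen operators}\label{app}

We need the discriminant of the Sen polynomial in a family, with control of its denominators. We obtain it from a quantitative form of overconvergence. For overconvergence itself see \cite{CC1}, and for families see \cite{BC,Bel}. Our approximation argument uses the complex of Herr \cite{Her}.

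\begin{propn}\label{sen}
Let $L'/\Q_p$ be finite and $\tau:L'\to\cO[1/p]$ an embedding. Let $R$ be a complete noetherian local $\cO$-algebra with finite residue field, carrying a continuous determinant of $\Gamma_{L'}$ of dimension $2$. For every large enough $c$ there are elements
$$r_{N,j}\in\fm_R^{\,jp^{N-c}}\qquad(N\ge c,\ j\ge0)$$
with the following property. Let $x:R\to\overline\Z_p$ be a local $\cO$-algebra map with $\val(x(\fm_R))>p^{c-N}$. Let $\rho_x$ be a representation with the induced determinant, and let $\kappa_1,\kappa_2$ be its Sen weights at $\tau$. Then
$$p^{2N+c}(\kappa_1-\kappa_2)^2=\sum_{j\ge0}p^{-j}x(r_{N,j}).$$
\end{propn}

\begin{proof}
\emph{Step 1: setup.}
Choose a finite extension $L/L'$ which trivializes the residual determinant, and such that $L(\mu_{p^\infty})/L$ is a totally ramified $\Z_p$-extension. Let $\gamma$ generate its Galois group, and let $L_N$ be the layer of degree $p^N$. Let $\mathcal G$ be the maximal pro-$p$ quotient of $\Gamma_L$, and $\fb$ the maximal ideal of $\Z_p[[\mathcal G]]$.

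The restriction of the determinant to $\Gamma_L$ factors through $\mathcal G$ \cite[Lem.~3.8]{Che}. Its Cayley--Hamilton algebra $\mathcal E$ is finite over $R$ \cite[Prop.~3.6]{WE}. So $\fb^{ci}$ maps into $\fm_R^i\mathcal E$. It follows that
\begin{equation}\label{trace}
\tr(\fb^{ci})\subset\fm_R^i,\qquad\rho_x(\fb^{ci})\subset x(\fm_R)^i\rho_x(\mathcal E),
\end{equation}
where $\rho_x(\mathcal E)$ is bounded.

Write $\mathbf A_L=W(k_L)((X))^\wedge$ with $X$ overconvergent, and $\mathbf E:=k_L((X))$. Let $\pol$ denote the order of the pole at $X=0$. We recall the following facts from \cite{CC1,CC2}.
\begin{itemize}
\item For some $s_1$, both $\varphi(X)/X^p$ and $\gamma(X)/X$ lie in $1+X\sum_{i\ge0}p^iX^{-s_1i}W(k_L)[[X]]$.
\item On $\mathbf E$ we have $\pol(\psi a)\le\pol(a)/p+c$. On $\mathbf E^{\psi=0}$ we have $\pol(a)\le\pol((\gamma-1)a)+c$.
\item For large $N$ there are equivariant evaluation maps $\iota_N$, with $\iota_{N+1}\varphi=\iota_N$, which send $X$ to a uniformizer $\varpi_N$ of $L_N$.
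\end{itemize}

Fontaine's functor, applied to the quotients of the left regular representation of $\mathcal G$, gives a free right module of rank one over $\varprojlim_n\mathbf A_L\otimes\Z_p[[\mathcal G]]/\fb^n$. Choose a generator $e$ congruent to $1$ modulo $\fb$. Write $\varphi(e)=eP$ and $\gamma(e)=eG$. Then $P\equiv G\equiv1$ modulo $\fb$, and
$$P\varphi(G)=G\gamma(P).$$
We write $\fb^i[[X]]$ for the power series with coefficients in $W(k_L)\otimes\fb^i$.

\smallskip
\emph{Step 2: an estimate in the Herr complex.}
We claim that there is $c_1$ with the following property. Suppose $a,b\in\mathbf E$ satisfy
$$\pol\big((\gamma-1)a-(\varphi-1)b\big)\le pm,\qquad m\ge0.$$
Then, after adding a pair $((\varphi-1)u,(\gamma-1)u)$ to $(a,b)$, we have $\pol(a)\le p(m+c_1)$ and $\pol(b)\le m+c_1$.

Taking $u=-\psi a$ replaces $\psi a$ by $\psi^2a$. After finitely many such steps, $\pol(\psi a)\le c$. Put $a':=a-\varphi\psi a\in\mathbf E^{\psi=0}$. Then $(\gamma-1)a'-(\varphi-1)b$ has a pole of order at most $pm+c$. Applying $\psi$ gives $\pol(b-\psi b)\le m+c$, and hence $\pol(b)\le m+c$. It follows that $\pol((\gamma-1)a')\le pm+c$, and the claim follows.

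\smallskip
\emph{Step 3: poles of linear growth.}
Put $s:=s_1+2c_1$ and $m_i:=si-c_1$ for $i\ge1$, with $m_0:=0$. We change $e$ so that $P=\sum_{i\ge0}P_i$ and $G=\sum_{i\ge0}G_i$, where $P_0=G_0=1$ and
$$P_i\in X^{-pm_i}\fb^i[[X]],\qquad G_i\in X^{-m_i}\fb^i[[X]].$$
Suppose this has been done modulo $\fb^n$, and let $P',G'$ be the sums over $i<n$. Put $a:=P-P'$ and $b:=G-G'$. Modulo $\fb^{n+1}$ we have
$$(\gamma-1)a-(\varphi-1)b\equiv P'\varphi(G')-G'\gamma(P').$$
On the right, only the terms $P_i\varphi(G_j)$ and $G_j\gamma(P_i)$ with $i,j<n$ and $1\le i+j\le n$ contribute. Modulo $\fb^{n+1}$, each has a pole of order at most
$$p(m_i+m_j)+s_1(n-i-j)\le p(sn-2c_1).$$
Apply Step 2 in $\mathbf E\otimes\fb^n/\fb^{n+1}$, and replace $e$ by $e(1+u)$. This produces $P_n$ and $G_n$. The successive changes of generator converge.

For any $s$, let $\mathbf B^s$ be the ring of sums $\sum_{i\ge0}X^{-si}a_i$ with $a_i\in\fb^i[[X]]$. After enlarging $s$, the elements $P^{\pm1}$, $G^{\pm1}$ and $(\gamma(X)/X)^{\pm1}$ lie in $1+X\mathbf B^s$. Thus $\gamma-1$ maps $eX^j\mathbf B^s$ into $eX^{j+1}\mathbf B^s$, and so
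\begin{equation}\label{gamma}
\gamma^{p^N}(e)\in e\big(1+p\mathbf B^s+X^{p^N}\mathbf B^s\big).
\end{equation}

\smallskip
\emph{Step 4: specialization.}
Fix $c_2$ such that $p^{c_2}$ is at least the ramification index of $L$. Then $p$ divides $\varpi_N^{p^{N+c_2}}$. Let $\mathcal A_N$ be the $p$-adically complete ring of formal sums $\sum_ia_iY^i$, with $a_i\in\cO_{L_N}\otimes\fb^i$. We evaluate such sums at $Y=\varpi_N^{-s}$. By \eqref{gamma}, the value under $\iota_N$ of the matrix of $\gamma^{p^{N+c_2}}$ is represented by an element of $1+p\mathcal A_N$. Let $\vartheta_N\in\mathcal A_N$ be its logarithm.

Let $x$ be as in the statement, with $c$ large. By \eqref{trace}, the images of $P^{\pm1}$ and $G^{\pm1}$ under $\rho_x$ converge on the annulus $0<\val(X)\le\val(\varpi_N)$. They therefore describe the overconvergent $(\varphi,\Gamma)$-module of $\rho_x|_{\Gamma_L}$. For large $N'$, the fibre of this module at $\iota_{N'}$ is the Sen module. Since $P$ is invertible on the annulus, $\varphi$ identifies the fibres at $\iota_N,\iota_{N+1},\dots$ equivariantly, after extension of scalars. Hence the Sen operator of $\rho_x$ is conjugate to
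$$\rho_x(\vartheta_N)\big/\big(p^{N+c_2}\log\chi_{\mathrm{cyc}}(\gamma)\big).$$

By \eqref{trace}, the coefficient of $Y^i$ in $2\tr(\vartheta_N^2)-\tr(\vartheta_N)^2$ lies in $\cO_{L_N}\otimes\fm_R^{\max(0,\lfloor i/c_3\rfloor-1)}$, for a fixed $c_3$. The value of this series at $x$ is a fixed nonzero multiple of $p^{2N}$ times the Sen discriminant, and that discriminant lies in $L'\otimes\overline\Q_p$. Apply an $\cO_{L'}$-linear retraction $\cO_{L_N}\to\cO_{L'}$, followed by $\tau$.

The $i$-th term then has denominator dividing $p^{j+1}$, where $j=\lfloor si/p^N\rfloor$. If $j\ge1$, its numerator lies in $\fm_R^{jp^{N-c}}$, provided $c$ is large. Grouping the terms according to $j$, and multiplying by a constant, gives the elements $r_{N,j}$.
\end{proof}

\end{document}
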